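\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\DeclareMathOperator{\dist}{dist}

\title{Classification of translating surfaces of low entropy in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove codimension reduction and rigidity theorems for two-dimensional translators of the mean curvature flow in $\R^{2+p}$, with no hypothesis on the second fundamental form. A complete translator of finite genus and entropy $\lambda$ lies in an affine subspace of dimension at most $2\lambda$. If it is simply connected and $\lambda<3$, then it is a plane, a bowl soliton, a grim reaper cylinder, a $\Delta$-wing, or one of the Joyce--Lee--Tsui translators in $\R^4$. The constants $2$ and $3$ are optimal. In particular, such a translator which is not a hypersurface is automatically Lagrangian. The Lagrangian structure is produced by a maximum principle for the Gauss map, whose equality case is detected by a topological degree.
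\end{abstract}

\maketitle

\section{Introduction}

Let $p\geq1$, let $\vec v\in\R^{2+p}$ be a unit vector, and let $X:\Sigma\to\R^{2+p}$ be a complete immersion of a connected surface without boundary, with second fundamental form $B$ and mean curvature vector $\bH$. We call $\Sigma$ a \emph{translator} if
\begin{equation}\label{eq:translator}
\bH=\vec v^{\perp}.
\end{equation}
The surfaces $\Sigma_t\doteq\Sigma+t\vec v$ then form an eternal solution of the mean curvature flow. Such solutions are the basic models of type II singularities. Equation \eqref{eq:translator} also says that $\Sigma$ is $\rho$-minimal for $\rho=-\langle\vec v,\cdot\rangle$, and its natural operator is the drift Laplacian $\Delta_\rho=\Delta+\langle\vec v^\top,\nabla\,\cdot\,\rangle$. The complexity of $\Sigma$ is measured by the \emph{entropy} of Colding and Minicozzi \cite{CM1},
\[
\lambda(\Sigma)\doteq\sup_{q,\tau}F_{q,\tau}(\Sigma),\qquad F_{q,\tau}(\Sigma)\doteq\frac1{4\pi\tau}\int_\Sigma e^{-|X-q|^2/4\tau}.
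\]

In codimension one, the mean convex translating surfaces are known. They are convex by Spruck and Xiao \cite{SX}. By Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}, they are the planes parallel to $\vec v$, the bowl soliton, the (possibly tilted) grim reaper cylinders and the $\Delta$-wings. Convexity can often be traded for a bound on the entropy. Hershkovits \cite{He} showed that the plane and the bowl are the only translators in $\R^3$ with $\lambda\leq\sqrt{2\pi/e}$. Chini \cite{Ch} showed that an embedded, simply connected translator with $\lambda<3$ contained in a slab of $\R^3$ is mean convex. Gama, Mart\'in and M{\o}ller \cite{GMM2} extended this to finite genus.

In higher codimension, the central questions are how many dimensions a translator can occupy and which translators are not hypersurfaces. One line of work assumes the quadratic pinching $|B|^2\leq c|\bH|^2$ of Andrews and Baker \cite{AB}. Following Naff \cite{Na} and Lee, Naff and Zhu \cite{LNZ}, Impera, Rimoldi and Ruatta \cite{IRR} proved that an $n$-dimensional translator with $c<\frac4{3n}$ has codimension one; see also \cite{Ly,Ru}. For surfaces, they showed that any $c<1$ leaves only planes. Without pinching, Colding and Minicozzi \cite{CM2} proved that an ancient flow lies in a subspace of dimension at most $C_n\lambda$, with a non-sharp constant $C_n$.

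A second line of work assumes that the translator is Lagrangian. Let $\gamma\subset\R^2$ be a complete self-expanding curve, $\vec\kappa=\gamma^\perp$, which is not a line, and let $y$ be its tangent angle. Joyce, Lee and Tsui \cite{JLT} found the Lagrangian translators
\begin{equation}\label{eq:JLT}
\Bigl\{\Bigl(s\,\gamma(y),\ y,\ \tfrac12\bigl(|\gamma(y)|^2-s^2\bigr)\Bigr):\ s\in\R\Bigr\}\subset\R^2\times\R\times\R\vec v .
\end{equation}
They form a one-parameter family of simply connected surfaces of entropy $2$, and they are part of Joyce's conjectural picture \cite{Jo}. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} asked whether other Lagrangian translators have the same blow-down, namely two planes meeting along a line. Such Lagrangian translators have recently been classified in \cite{TP}.

Here we address both questions for surfaces, assuming neither pinching nor a Lagrangian structure.

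\begin{thm}[Codimension reduction]\label{thm:codim}
Let $\Sigma\subset\R^{2+p}$ be a complete, connected translator of finite genus and finite entropy. Then $\Sigma$ is contained in an affine subspace parallel to $\vec v$ of dimension at most $2\lambda(\Sigma)$.
\end{thm}

Equality holds for the plane and for the translators \eqref{eq:JLT}. For the bowl soliton, $2\lambda=3.04\ldots$, so the bound again gives the exact dimension.

\begin{thm}[Classification]\label{thm:class}
Let $\Sigma\subset\R^{2+p}$ be a complete, connected translator. Assume either that $\Sigma$ is simply connected and $\lambda(\Sigma)<3$, or that $\Sigma$ has genus zero and $\lambda(\Sigma)\leq2$. Then one of the following holds:
\begin{enumerate}
\item $\Sigma$ lies in a $3$-dimensional affine subspace, and it is a plane, a bowl soliton, a (possibly tilted) grim reaper cylinder or a $\Delta$-wing;
\item $\Sigma$ spans a $4$-dimensional affine subspace, and it is congruent to a Joyce--Lee--Tsui translator \eqref{eq:JLT}.
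\end{enumerate}
\end{thm}

The bound $\lambda<3$ is optimal, because the pitchforks of \cite{HMW} are simply connected and have entropy $3$. Quadratic pinching separates the two alternatives exactly. The surfaces in (1) satisfy $|B|^2\leq|\bH|^2$, whereas the best pinching constants of the surfaces in (2) fill the interval $(1,\infty)$; see Appendix \ref{app}.

Both theorems apply to singularities. A translator which is a smooth blow-up limit of a flow of closed surfaces, at a point of Gaussian density $\Theta$, has finite genus and entropy at most $\Theta$. It therefore spans at most $2\Theta$ dimensions. For a flow of spheres with $\Theta\leq2$, it belongs to the list above, whatever the codimension of the flow.

The surfaces \eqref{eq:JLT} are also symplectic for a suitable complex structure \cite{HLSZ}. In the symplectic class, genus zero is a conclusion rather than a hypothesis.

\begin{thm}[Symplectic translators]\label{thm:sympl}
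Let $\Sigma\subset\mathbb C^2$ be a complete, connected symplectic translator of finite genus with $\lambda(\Sigma)\leq2$. Then $\Sigma$ lies in a real hyperplane or is congruent to a translator \eqref{eq:JLT}.
\end{thm}

We do not know whether equality can occur in Theorem \ref{thm:codim} when $\lambda>2$, nor whether there are translators of entropy two and finite positive genus spanning $\R^4$.

The main new ingredient is Theorem \ref{thm:degree}. The Gauss map of an oriented surface in $\R^4$ has two components, each with values in $\mathbb S^2$. We show that, on a translator, a component which maps the boundary of a domain into a hemisphere has nonpositive degree. The degree is zero only if the whole domain is mapped into the closed hemisphere. In the case which leads to alternative (2), the two degrees add up to $-1$. One of them therefore vanishes, and this confines the corresponding component to a great circle. That is the Lagrangian condition. The sign of the degree is an analogue of the theorem of Webster \cite{We} and Wolfson \cite{Wo} on complex points of minimal surfaces in K\"ahler surfaces.

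Several supporting arguments adapt known ideas. The integral curvature bound follows Ilmanen \cite{Il2}. The count of critical points is of Rad\'o type, as in \cite{Ch}. The use of the spectrum of the blow-down to bound the codimension comes from \cite{CM2} and from Stryker and Sun \cite{SS}. Points of density two are used to force rigidity in \cite{LSS}. In $\R^3$, asymptotic planes of translators in slabs were obtained in \cite{GMM1}, and planar ends were treated in \cite{LT}.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:sub} studies subsolutions of $\Delta_\rho$. Section \ref{sec:blow} shows that blow-downs converge smoothly, even with multiplicity, and Section \ref{sec:codim} derives the bound on the codimension. Section \ref{sec:two} describes translators of entropy two at infinity. Section \ref{sec:gauss} treats the Gauss map, and Section \ref{sec:rigid} identifies the resulting Lagrangian surface. The main theorems are assembled in Section \ref{sec:proofs}. Appendix \ref{app} contains formulas for \eqref{eq:JLT}.

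\section{Notation and preliminaries}\label{sec:prelim}

Unless otherwise stated, $\Sigma$ is a complete, connected translator of finite genus $g$ and finite entropy $\lambda$. Subsets of $\R^{2+p}$ are identified with their preimages in $\Sigma$, so areas are counted with multiplicity. Since $|\bH|\leq1$, intrinsic unit balls have area bounded below. Hence $\Sigma$ is properly immersed. It is also real analytic and noncompact.

\subsection{Basic identities}

We write $X=(x,z)\in\R^{1+p}\times\R$, where $z=\langle X,\vec v\rangle$, and we call the first factor \emph{horizontal}. For a function $\varphi$ on $\R^{2+p}$,
\begin{equation}\label{eq:ambient}
\Delta_\rho\varphi=\operatorname{tr}_{T\Sigma}D^2\varphi+\partial_z\varphi .
\end{equation}
In particular,
\begin{equation}\label{eq:basic}
\Delta_\rho x=0,\quad\Delta_\rho z=1,\quad 2\leq\Delta_\rho|x|^2\leq4,\quad\Delta_\rho e^{-z}\leq0,\quad\Delta z=|\bH|^2=1-|\nabla z|^2 .
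\end{equation}
We also use the following consequences of \eqref{eq:translator} and of Simons' identity \cite[Sections 3 and 5]{IRR}:
\begin{equation}\label{eq:simons}
\nabla^\perp\bH=-B(\cdot,\vec v^\top),\qquad\Delta_\rho|B|^2\geq-C|B|^4 .
\end{equation}
For $r\geq1$ we set
\[
Q_r\doteq\{|x|\leq r,\ |z|\leq r^2\},\qquad\|u\|_r\doteq\sup_{\Sigma\cap Q_r}|u| .
\]
The area of $\Sigma\cap Q_r$ is at most $C\lambda r^3$. We denote by $V$ the space of restrictions to $\Sigma$ of affine functions of $x$. The smallest affine subspace parallel to $\vec v$ which contains $\Sigma$ has dimension $\dim V$.

\subsection{Rescaled flows}

Given $r_j\to\infty$ and $q_j\in\R^{2+p}$, consider the flows
\begin{equation}\label{eq:rescaled}
M^j_t\doteq r_j^{-1}\bigl(\Sigma-q_j+r_j^2t\,\vec v\bigr),\qquad t\in\R .
\end{equation}
If $q_j$ is horizontal, then $M^j_t\cap\{z=0\}$ is the slice $\Sigma\cap\{z=-r_j^2t\}$, translated and scaled. We rely on the following standard facts.
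\begin{enumerate}
\item[(B1)] A subsequence converges to an integral Brakke flow of entropy at most $\lambda$, and the spacetime supports converge locally in the Hausdorff sense. Except at countably many times, the limit is $\nu_t\times\R\vec v$, where $\nu_t$ is a one-dimensional Brakke flow \cite{Il1}. It is a cycle mod $2$, so at a junction an even number of arcs meet, counted with multiplicity \cite{Wh2}.
\item[(B2)] If a limit of smooth proper flows has Gaussian density one at an interior point of spacetime, then the convergence is smooth, with multiplicity one, in a full neighbourhood of that point \cite{Wh1}.
\item[(B3)] If $q_j=0$, we call the limit a \emph{blow-down}. By Huisken's monotonicity formula \cite{Hu}, it is self-shrinking for $t<0$, and the Gaussian length of $\nu_{-1}$ equals $\lambda$.
\item[(B4)] An integral Brakke flow supported in a plane is, at almost every time, an integer multiple of that plane. This follows from the perpendicularity of the mean curvature and the constancy theorem.
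\end{enumerate}

\section{Subsolutions of the drift Laplacian}\label{sec:sub}

Let $\mathcal S$ be the set of nonzero, nonnegative, locally Lipschitz functions on $\Sigma$ such that $\Delta_\rho u\geq0$ weakly and $\|u\|_r=O(r^2)$.

\begin{lem}\label{lem:sub}
The following hold.
\begin{enumerate}
\item[(i)] If $u_1,\dots,u_k\in\mathcal S$ are positive on pairwise disjoint sets, then $k\leq C\lambda$.
\item[(ii)] Let $L\geq10^3$, $r\geq4$ and $u\in\mathcal S$. If $\|u\|_{Kr}\leq K^3\|u\|_r$ for all $K\geq1$, then
\[
\sup\{u:\ z=r^2,\ |x|\leq Lr\}\geq\tfrac12\|u\|_r .
\]
In particular, no $u\in\mathcal S$ vanishes identically on a set $\{z\geq Z,\ |x|\leq L\sqrt z\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each $u_i$ is a subsolution of the heat equation along $\Sigma_t$. We use the local mean value inequality \cite[Proposition 4.25]{Ec}, whose proof holds in any codimension. A point of $\Sigma$ spends time at most $2r$ in a ball of radius $r$, so
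\[
\|u_i\|_r^2\leq Cr^{-3}\int_{\Sigma\cap Q_{2r}}u_i^2\leq C\lambda\,\theta_i\|u_i\|_{2r}^2 ,
\]
where $\theta_i$ is the fraction of the area of $\Sigma\cap Q_{2r}$ on which $u_i>0$. Since $\sum_i\theta_i\leq1$, the product $\prod_i\|u_i\|^2_r$ grows at least by the factor $(k/C\lambda)^k$ when $r$ is doubled. This product is $O(r^{4k})$, hence $k\leq16C\lambda$.

(ii) On $\{z\leq r^2\}$ let $\psi\doteq1+r^{-2}(|x|^2+8(r^2-z))$. Then $\Delta_\rho\psi\leq-4r^{-2}$ and $|\nabla\psi|^2\leq4r^{-2}\psi$, so $\Delta_\rho\psi^2\leq0$. Let $m$ be the supremum in the statement. The inequality
\[
u\leq m+L^{-1}\|u\|_r\,\psi^2
\]
holds on $\{z=r^2\}$ and outside a compact set. By the maximum principle it holds on $\{z\leq r^2\}$. Since $\psi\leq18$ on $Q_r$, we get $m\geq\frac12\|u\|_r$. For the last assertion, note that a maximum point of $R^{-3}\|u\|_R$ on $[R_0,\infty)$ satisfies the hypothesis, and $R_0$ is arbitrary.
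\end{proof}

\begin{lem}\label{lem:finite}
Every end of $\Sigma$ supports an element of $\mathcal S$, and $\Sigma$ has finite topology. Every nonconstant $f\in V$ has finitely many critical points.
\end{lem}

\begin{proof}
Let $E$ be an unbounded component of the complement of a compact smooth domain. The function $\varphi=\max\{|x|^2,z\}$ is a subsolution. Suppose it were bounded on $E$. The subsolution $|x|^2-2z-\varepsilon e^{-z}$ would tend to $-\infty$ along $E$, and so would attain its maximum on $\partial E$. Letting $\varepsilon\to0$ would bound $z$ from below, contradicting properness. Hence $(\varphi-R)_+1_E\in\mathcal S$ for large $R$. Lemma \ref{lem:sub}(i) bounds the number of ends, so $b_1\doteq\dim H_1(\Sigma;\mathbb Z_2)$ is finite.

Since $\Delta_\rho f=0$, the critical points of $f$ are isolated saddles. Near each one there are at least two \emph{upper} sectors, where $f$ exceeds the critical value, separated by lower sectors. Take critical points $p_1,\dots,p_N$ with $f(p_1)\leq\dots\leq f(p_N)$, and put
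\[
U_i\doteq\{f>f(p_i)\}\cup\{p_l:l>i\},\qquad U_i'\doteq U_i\cup\{p_i\}.
\]
Then $U'_{i+1}\subset U_i$. Call $p_i$ \emph{separating} if its upper sectors lie in distinct path components of $U_i$.

If $p_i$ is not separating, there is a simple loop in $U_i'$ which passes through $p_i$ from one upper sector to another. These loops are independent in $H_1(\Sigma;\mathbb Z_2)$. Indeed, suppose that a sum of them bounds a compact region, and let $i$ be the least index involved. Then $f\geq f(p_i)$ on the boundary of the region, while the region contains a lower sector at $p_i$. This contradicts the minimum principle. So at most $b_1$ of the points are not separating.

Next we run through the separating points in order, keeping a family of disjoint path components of the sets $U_l$. At $p_i$ we discard the member containing $p_i$, if there is one, and add two components of $U_i$ adjacent to $p_i$. The family grows at each step. Each member contains a component $T$ of some set $\{f>c\}$, and $(f-c)1_T\in\mathcal S$. By Lemma \ref{lem:sub}(i), $N\leq b_1+C\lambda$.
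\end{proof}

\section{Blow-downs of translators of finite genus}\label{sec:blow}

In this section $M^j_t$ is a convergent sequence \eqref{eq:rescaled} with $q_j$ horizontal.

\subsection{Convergence of slices}

\begin{lem}\label{lem:slices}
Let $I$ be an open interval on which $\nu_t$ is weakly continuous. Along a subsequence, there are $t_j\to t_*\in I$ such that the slices $M^j_{t_j}\cap\{z=0\}$ are transverse and converge in $C^1_{\rm loc}$, as immersed curves. The limit is a locally finite family of proper $W^{2,2}_{\rm loc}$ curves whose total length measure is $\nu_{t_*}$.
\end{lem}

\begin{proof}
The constants below are unaffected by translations, so we take $q_j=0$ and write $r=r_j$. Fix $R\geq1$. Let $0\leq\varphi\leq1$ be a cutoff equal to $1$ on $Q_{Rr}$, supported in $Q_{2Rr}$, with $|\partial_z\varphi|+|D\varphi|^2+|D^2\varphi|\leq Cr^{-2}$. By \eqref{eq:basic},
\[
\int\varphi^2|\bH|^2=-\int\langle D\varphi^2,\vec v-\bH\rangle ,
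\]
and Young's inequality gives $\int\varphi^2|\bH|^2\leq C_Rr$.

Let $K$ be the Gauss curvature, and let $s>0$ be a regular value of $\psi=\varphi^2$. We apply Gauss--Bonnet to $\{\psi\geq s\}$ and bound the number of boundary curves by Fenchel's theorem. This gives
\[
-\int_{\{\psi\geq s\}}K\leq4\pi g+2\int_{\{\psi=s\}}|\vec\kappa|,\qquad\text{where}\quad|\vec\kappa||\nabla\psi|\leq2|B||D\psi|+|D^2\psi| .
\]
We integrate over $s\in(0,1)$, and use $-2K=|B|^2-|\bH|^2$ and Young's inequality. The result is
\begin{equation}\label{eq:B2}
\int_{\Sigma\cap Q_{Rr}}|B|^2\leq C_Rr .
\end{equation}
By the coarea formula we can choose $t_j$ in a compact subinterval of $I$ so that $\Gamma_j\doteq\Sigma\cap\{z=-r^2t_j\}$ is a regular level set and, for every $R$,
\begin{equation}\label{eq:good}
\int_{\Gamma_j\cap\{|x|\leq Rr\}}\frac{|B|^2}{|\nabla z|}\leq\frac{C_R'}{r}.
\end{equation}
The curvature of $\Gamma_j$ is at most $|B|/|\nabla z|$.

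We claim that $|\bH|\to0$ uniformly on $\Gamma_j\cap\{|x|\leq Rr\}$. Suppose that $|\bH|\geq\varepsilon$ at some point. By \eqref{eq:simons} and \eqref{eq:good}, $|\bH|$ varies by $o(1)$ along arcs of length at most one. So $|B|\geq\varepsilon/2$ on such arcs through that point. By \eqref{eq:good}, the component of $\Gamma_j$ is then closed, shorter than one, and of total curvature $o(1)$. This contradicts Fenchel's theorem. Hence the rescaled slices have curvature locally bounded in $L^2$.

It remains to identify their length measures. For $\chi\in C_c^\infty(\R^{1+p})$ let
\[
m_j(t)\doteq r^{-1}\int_{\{z=-r^2t\}}\chi^2(x/r)\,|\nabla z| .
\]
By the coarea formula and \eqref{eq:B2}, $m_j\to\nu_t(\chi^2)$ in the sense of distributions in $t$. Moreover, $\operatorname{div}(\chi^2(x/r)\nabla z)\geq-r^{-2}|D\chi|^2$. The divergence theorem then gives $m_j(t')\leq m_j(t)+C(t'-t+r^{-1})$ for regular levels with $t<t'$. As $\nu_t$ is continuous, $m_j(t_j)\to\nu_{t_*}(\chi^2)$ when $t_j\to t_*$. We conclude by parametrizing by arc length and applying Arzel\`a--Ascoli.
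\end{proof}

Let us apply this to a blow-down, with $I=(-\infty,0)$. Two $W^{2,2}$ curves have the same curvature almost everywhere on their intersection. So each limit curve solves the shrinker equation $\vec\kappa=x^\perp/2t_*$, and is therefore smooth and planar. Being proper, it is a line through the origin or a closed Abresch--Langer curve, possibly a circle and possibly multiply covered \cite{AL}. By uniqueness for the equation, two arcs of the support which meet either coincide or have distinct tangent lines.

A closed shrinking curve of turning number $m$ has Gaussian length at least $m\sqrt{2\pi/e}$, by Baldauf and Sun \cite[Theorem A]{BS}. Hence, if there are $k$ lines and the closed curves have turning numbers $m_i$,
\begin{equation}\label{eq:entropy}
\lambda\geq k+\sqrt{2\pi/e}\,\sum_im_i,\qquad\sqrt{2\pi/e}=1.52\ldots
\end{equation}
Up to rotations there are finitely many closed shrinking curves of each turning number. We fix $L\geq10^3$ such that those allowed by \eqref{eq:entropy} lie in $\{|x|<L/2\}$ at time $-1$.

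\subsection{Smooth convergence}

\begin{prop}\label{prop:sheets}
Let $I$ be an open interval with $0\notin I$. Assume either that $I\subset(-\infty,0)$ and $\nu_t$ is a blow-down, or that $\nu_t$ is a static finite union of lines, with multiplicities, for $t\in I$. Then the convergence is smooth on $I$: locally, $M^j_t$ is a union of sheets, each of which converges smoothly with multiplicity one.
\end{prop}

\begin{proof}
Fix $(x_0,t_0)$ in the support, with $t_0\in I$. Choose an affine function $f$ of $x$ with $f(x_0)=0$ and $|Df|=1$, whose derivative along each arc through $x_0$ is nonzero. Take $\delta\ll\delta'\ll1$ and an interval $J\ni t_0$ of length much less than $\delta^2$. For $t\in J$, the part of $\nu_t$ in $U\doteq\{|f|\leq\delta\}\cap B_{\delta'}(x_0)$ consists of $m$ graphs over $[-\delta,\delta]$, counted with multiplicity, which stay away from $\partial B_{\delta'}(x_0)$.

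Apply Lemma \ref{lem:slices} in $J$ on both sides of $t_0$. This gives two heights $\zeta_-<\zeta_+$ with $2(\zeta_+-\zeta_-)<\delta^2r_j^2$. Let $\Sigma^j$ be the part of $\Sigma$ with $x\in q_j+r_jU$ and $\zeta_-\leq z\leq\zeta_+$, and let $f_j\doteq r_jf((x-q_j)/r_j)$. The top and the bottom of $\Sigma^j$ each consist of $m$ arcs, along which $f_j$ has nonzero derivative. Since $|\zeta_\pm|\to\infty$ with the same sign, Lemma \ref{lem:finite} shows that $f_j$ has no critical points in $\Sigma^j$ for large $j$. Hence $f_j$ makes $\Sigma^j$ a trivial bundle over $[-\delta r_j,\delta r_j]$. The fibre is a compact one-manifold with $2m$ boundary points.

Every component of $\Sigma^j$ meets the top. Otherwise the subsolution $2z-f_j^2$ would be at most $2\zeta_-$ on its boundary, and hence everywhere on it. This is false at interior points of the fibre $\{f_j=0\}$. Counting boundary points, we see that $\Sigma^j$ consists of $m$ strips, each joining one bottom arc to one top arc. Each strip generates a proper flow near $(x_0,t_0)$.

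Suppose first that the support is a single arc near $x_0$. Each strip is mapped by $(f_j,z)$ onto the whole rectangle, so its limit has multiplicity at least one. The $m$ multiplicities add up to $m$. Hence all of them equal one, and (B2) applies.

If $x_0$ is a crossing, the previous case gives smooth convergence away from the crossing. Each strip therefore converges, with multiplicity one, to the arc followed by its top edge. Again (B2) applies.
\end{proof}

Since this holds for every blow-down, there is $Z$ such that $z$ makes
\[
\Sigma\cap\{z\geq Z,\ |x|\leq L\sqrt z\}
\]
a trivial bundle over $[Z,\infty)$. Its components are half-strips, which we call \emph{planar sheets}, and half-cylinders. They correspond to the lines and to the closed curves of any blow-down. From now on the closed curves are parametrized as limits of the half-cylinders.

\section{Codimension reduction}\label{sec:codim}

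Regard a blow-down, for $t<0$, as the abstract disjoint union of its $k$ lines and its closed curves. On the time $-1$ slice, let $\mathcal L\doteq\Delta-\frac12\langle x,\nabla\,\cdot\,\rangle$. An eigenfunction with $\mathcal L\phi=-\mu\phi$ generates the caloric function $(-t)^\mu\phi(x/\sqrt{-t})$. Let $\mathcal H$ be the span of those with $\mu\leq\frac12$.

A line contributes two dimensions to $\mathcal H$. A closed curve of turning number $m$ winds monotonically $m$ times around the origin. Its two coordinates are therefore eigenfunctions with $\mu=\frac12$ and exactly $2m$ zeros. By the oscillation theorem for periodic Sturm--Liouville problems, the curve contributes $2m+1\leq3m$ dimensions. By \eqref{eq:entropy},
\begin{equation}\label{eq:dimH}
\dim\mathcal H=2k+\sum_i(2m_i+1)\leq2\lambda .
\end{equation}

\begin{prop}\label{prop:limit}
Let $u_j\in V\setminus\{0\}$ and $r_j\to\infty$. Along a subsequence, the functions $u_j/\|u_j\|_{r_j}$ converge smoothly, on the corresponding blow-down and for $t<0$, to a nonzero element of $\mathcal H$.
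\end{prop}

\begin{proof}
Only finitely many curves can occur up to rotations. So there is $\delta\in(0,\frac12]$ such that no eigenvalue satisfies $1<2\mu\leq1+\delta$. Call $r$ \emph{regular} for $u$ if $\|u\|_{Kr}\leq K^{1+\delta}\|u\|_r$ for all $K\geq1$. A maximum point of $R^{-1-\delta}\|u\|_R$ on a half-line $[R_0,\infty)$ is regular. Hence every $u\in V$ has arbitrarily large regular radii.

Suppose first that $r_j$ is regular for $u_j$. By Proposition \ref{prop:sheets} and parabolic estimates, a subsequence converges to a caloric function $\bar u$ with
\[
|\bar u|\leq\max\{1,|x|,\sqrt{-t}\}^{1+\delta}.
\]
It does not depend on $z$, because a vertical translation of $M^j$ by $z$ amounts to a time shift by $z/r_j$. Expanding in eigenfunctions and letting $t\to-\infty$ gives $\bar u\in\mathcal H$. Lemma \ref{lem:sub}(ii), applied to $|u_j|$, gives $\bar u\neq0$. All terms of $\bar u$ have parabolic degree at most one, so there is $c>0$ with
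\begin{equation}\label{eq:lower}
\liminf_j\frac{\|u_j\|_{\varepsilon r_j}}{\|u_j\|_{r_j}}\geq c\,\varepsilon\qquad\text{for all }\varepsilon\in(0,1].
\end{equation}
Choose $\varepsilon<\frac12$ with $c\varepsilon^{-\delta}>4$. For large $j$, the maximum of $R^{-1-\delta}\|u_j\|_R$ on $[\varepsilon r_j,\infty)$ is attained in $[\varepsilon r_j,r_j/2]$. That interval therefore contains a regular radius.

Arguing by contradiction, we obtain $\varepsilon_0>0$ and $r_0$, independent of $u$, with the following property. If $r\geq r_0$ is regular for $u$, then so is some radius in $[\varepsilon_0r,r/2]$. Descending from a large regular radius, we find that every interval $[r,r/\varepsilon_0]$ with $r\geq r_0$ contains a regular radius. The general case now follows from the regular case and \eqref{eq:lower}.
\end{proof}

\begin{cor}\label{cor:dim}
One has $\dim V\leq2\lambda$.
\end{cor}

\begin{proof}
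Fix a blow-down, and $\dim\mathcal H$ points on it at which no nonzero element of $\mathcal H$ vanishes simultaneously. If $\dim V>\dim\mathcal H$, there are nonzero $u_j\in V$ which vanish at approximating points of $M^j$. This contradicts Proposition \ref{prop:limit}. Now use \eqref{eq:dimH}.
\end{proof}

\section{Translators of entropy two}\label{sec:two}

Throughout this section $\lambda=2$. By (B3) and \eqref{eq:entropy}, every blow-down consists for $t<0$ of two lines, possibly equal. Let $S_1,S_2$ be the two planar sheets.

\subsection{The asymptotic planes}

\begin{lem}\label{lem:Pi}
There is a horizontal linear subspace $\Pi$ of dimension $1$ or $2$ such that
\[
\|\dist(x,\Pi)\|_r=O(r^\varepsilon)\qquad\text{for every }\varepsilon>0 .
\]
If $\dim\Pi=2$, then all blow-downs consist, for $t<0$, of the same two distinct lines.
\end{lem}

\begin{proof}
For $u\in V$, write $\beta_i(r)\pm\alpha_i(r)$ for the values of $u$ at the two endpoints of the arc $S_i\cap\{z=r^2,|x|\leq r\}$, labelled continuously in $r$. Set $\alpha=(\alpha_1,\alpha_2)$ and $\beta=(\beta_1,\beta_2)$. Elements of $\mathcal H$ are affine on each line. So Proposition \ref{prop:limit} shows that $|\alpha|+|\beta|$ is comparable to $\|u\|_r$, and that
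\begin{equation}\label{eq:double}
(\alpha,\beta)(\theta r)=(\theta\alpha,\beta)(r)+o(\|u\|_r),\qquad1\leq\theta\leq2,
\end{equation}
uniformly in $u$ and $\theta$.

Let $\varrho\doteq|\alpha|/|\beta|\in[0,\infty]$. For each $K>1$ and all large $r$, the inequality $\varrho(r)\geq1/K$ implies $\varrho(2r)\geq\min\{\frac32\varrho(r),2K\}$. Hence each $u\neq0$ is of one of two types. Either $\varrho\to0$ and $\|u\|_r=r^{o(1)}$, or $\varrho\to\infty$ and $\|u\|_r=r^{1+o(1)}$.

Let $\Pi^\perp$ be the space of horizontal vectors $e$ such that $\langle e,x\rangle$ vanishes on $\Sigma$ or is of the first type. Let $V_1\doteq\{\langle e,x\rangle:e\in\Pi\}$. The condition $\varrho(r)>K$ is open in $u$ and persists when a large $r$ is doubled. So $\varrho\to\infty$ uniformly on $V_1\setminus\{0\}$. In particular, $u\mapsto\alpha(r)\in\R^2$ is injective on $V_1$ for large $r$, and $\dim\Pi\leq2$. All blow-downs lie in $\Pi$, so $\dim\Pi\geq1$.

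Now let $\dim\Pi=2$. For large $r$ choose $f_1,f_2\in V_1$ with $\alpha(r)=(1,0)$ and $\alpha(r)=(0,1)$, respectively. The images of the two arcs under $(f_1,f_2)$ converge to segments of the coordinate axes, so they meet. Hence there are $p_i\in S_i\cap\{z=r^2\}$ with $|x(p_i)|=o(r)$ and the same projection to $\Pi$. It follows that $|X(p_1)-X(p_2)|\leq r^{1/4}$. Near this height $|B|=o(1/r)$ on the sheets, and so
\[
F_{X(p_1),\,r}(\Sigma)\geq2-Cr^{-1/4}.
\]
The same holds with $2r$ in place of $r$.

Consider the flow $M_t=r^{-1}(\Sigma+r^2t\vec v)$, which has entropy $2$. We apply the monotonicity formula at the two centres just found. These have the form $(X_i,t_i)$ with $X_i=o(1)$, $t_1=-1+o(1)$ and $t_2=-4+o(1)$. We find that the fields
\[
Y_i\doteq2(t_i-t)\bH+(X-X_i)^\perp
\]
are $O(r^{-1/8})$ in $L^2$ on $\{|X|\leq5,\ -10\leq t\leq-8\}$. All their derivatives are bounded, by Proposition \ref{prop:sheets}. By interpolation they are $O(r^{-\kappa})$ in $C^2$ on smaller sets, with $\kappa=1/16$.

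At $t=-9$ we eliminate $\bH$ between $Y_1$ and $Y_2$. This gives $(X-X_*)^\perp=O(r^{-\kappa})$ in $C^2$, for a constant vector $X_*=o(1)$. Therefore both
\[
B(\cdot,(X-X_*)^\top)=-\nabla^\perp(X-X_*)^\perp\qquad\text{and}\qquad B(\cdot,\vec v^\top)=-r^{-1}\nabla^\perp\bH
\]
are $O(r^{-\kappa})$ in $C^1$. Near $\{z=0,|x|=3\}$, the vectors $(X-X_*)^\top$ and $\vec v^\top$ are uniformly independent. So there $B=O(r^{-\kappa})$ in $C^1$, and then $B(\cdot,\vec v^\top)=O(r^{-1-\kappa})$.

Scaling back, along each curve $S_i\cap\{|x|^2=z\}$ we have
\[
|B|=O(z^{-(1+\kappa)/2}),\qquad|B(\cdot,\vec v^\top)|=O(z^{-1-\kappa/2}).
\]
The unit tangent of this curve is $\vec v^\top+O(z^{-1/2})$. Hence the tangent plane of $\Sigma$ converges along it, at the rate $z^{-\kappa/2}$. This shows that the two lines do not depend on the blow-down.

If the lines coincided, a nonzero $u\in V_1$ vanishing on them would satisfy $r|\nabla u|=O(r^{1-\kappa})$ at the endpoints of both arcs. By Proposition \ref{prop:limit}, $r|\nabla u|=|\alpha_i|+o(\|u\|_r)$ at these points. This is impossible for a function of the second type.
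\end{proof}

\begin{lem}\label{lem:curv}
In the region $\{z>0,\ |x|\leq z^{2/3}\}$, one has $z|B|^2\to0$ as $z\to\infty$.
\end{lem}

\begin{proof}
If $\dim\Pi=2$, blow down a sequence of points by $r_j=\max\{|x_j|,\sqrt{z_j}\}$. The limit point has $t\leq0$ and is not the spacetime origin. Near it, the convergence to the two lines is smooth, by Proposition \ref{prop:sheets} and (B2). So $r_j|B|\to0$.

Let $\dim\Pi=1$ and $P\doteq\Pi\times\R\vec v$. For a large height $\zeta$, put $\sigma\doteq\zeta^{1/4}$ and $\Theta(q,t)\doteq F_{q,\sigma^2}(\Sigma_t)$. We claim that, for $q,q'\in\Pi$ with $|q|\leq\zeta$ and $|q-q'|\leq\sigma$, and for $t\in[-\zeta,0]$,
\begin{equation}\label{eq:chain}
\Theta(q,t)\geq\tfrac32\quad\Longrightarrow\quad\Theta(q',t-\sigma^2)\geq\tfrac32 .
\end{equation}
If not, rescale a sequence of counterexamples by $\sigma$ about $(q,t)$. By Lemma \ref{lem:Pi}, the limit is supported in $P$. By (B4) and the monotonicity formula, it equals $2P$ at negative times. Then $\Theta(q',t-\sigma^2)\to2$, a contradiction.

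At height $\zeta/4$ both sheets pass within $o(\sigma)$ of the axis $\{x=0\}$, so $\Theta(0,-\zeta/4)\geq\frac32$. We apply \eqref{eq:chain} $\lfloor\sqrt\zeta/4\rfloor$ times. This gives $t\geq-\zeta/2$ such that $\Theta(q,t)\geq\frac32$ for all $q\in\Pi$ with $|q|\leq\zeta^{3/4}/5$.

Now take $\zeta_j\to\infty$, $r_j=\sqrt{\zeta_j}$ and $q_j\in\Pi$ with $|q_j|\leq\zeta_j^{2/3}$ in \eqref{eq:rescaled}. As before, the limit equals $2P$ for $t<-\frac12$. Proposition \ref{prop:sheets}, used at $t=-1$, gives the conclusion.
\end{proof}

\begin{prop}\label{prop:planes}
There are horizontal affine lines $\ell_1,\ell_2$ such that, on $S_i$, one has $\dist(x,\ell_i)=O(z^{-3})$, and the tangent planes converge at the rate $O(z^{-4})$. If $\ell_1$ and $\ell_2$ are parallel, then $\Sigma$ lies in a slab of a $3$-dimensional affine subspace.
\end{prop}

\begin{proof}
For large $Z'$, Lemma \ref{lem:curv} and \eqref{eq:simons} show that $|B|^2$ is a subsolution of $\Delta_\rho+\frac1{4z}$ on $\mathcal R\doteq\{z\geq Z',|x|\leq z^{2/3}\}$. The function $z^{-1/2}$ is a positive supersolution. So is $\psi\doteq z^{-10}e^{|x|^2/8z}$, because \eqref{eq:ambient} gives
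\[
\frac{\Delta_\rho\psi}{\psi}\leq-\frac{10}z-\frac{|x|^2}{8z^2}+\frac1{2z}+\frac{|x|^2}{16z^2}+O(z^{-4/3})\qquad\text{on }\mathcal R .
\]
We have $|B|^2\leq C\psi$ on $\partial\mathcal R$, and $|B|^2=o(z^{-1/2})$ at infinity. Hence $|B|^2\leq C\psi+\varepsilon z^{-1/2}$ on $\mathcal R$ for every $\varepsilon>0$. So $|B|=O(z^{-5})$ on the sheets. Integrating twice gives the asymptotic planes. They are parallel to $\vec v$ because $\vec v^\perp=\bH\to0$.

Recall that $\|u\|_r$ is comparable to $|\alpha|+|\beta|$. So an affine function of $x$ which vanishes on $\ell_1\cup\ell_2$ vanishes on $\Sigma$, and one which is constant on each line is bounded on $\Sigma$. This proves the last assertion.
\end{proof}

\subsection{Connectedness at infinity}

\begin{lem}\label{lem:end}
The surface $\Sigma$ has exactly one end.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:sub}(ii) and \ref{lem:finite}, every end contains the tail of a sheet. So, if the lemma fails, there are exactly two ends $E_1,E_2$, and $E_i$ contains the tail of $S_i$. For large $R$, the subsolution $(\dist(x,\ell_i)-R)_+1_{E_i}$ vanishes on both sheets, and hence everywhere. Thus $E_i$ lies at bounded distance from $\ell_i\times\R\vec v$.

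The blow-downs of $E_i$ alone are Brakke flows away from $\{x=0,t=0\}$. They are supported in a plane and have multiplicity one for $t<0$. By (B2) and (B4), the multiplicity stays equal to one for $t\geq0$, and the convergence is smooth.

Let $s$ be arc length along $\ell_i$. Outside a compact set, $E_i$ is then the graph of a bounded map $u(s,z)$. Parabolic estimates on the rescaled flows give $|u_s|\leq C/r$ and $|u_z|\leq C/r^2$ where $|s|+\sqrt{|z|}$ is comparable to $r$. Fix a cutoff $\chi\geq0$ equal to $1$ near $0\in\R^2$. Let $\varphi=\chi(s/r,z/r^2)$ on each end and $\varphi=1$ elsewhere. On each end, $\nabla\varphi$ is supported in a region of area $O(r^3)$, where
\[
\langle\nabla\varphi,\nabla z\rangle\,dA=\bigl(\partial_z\varphi+O(r^{-4})\bigr)\,ds\,dz .
\]
Therefore $\int\varphi|\bH|^2=-\int\langle\nabla\varphi,\nabla z\rangle=O(1/r)$, and $\bH\equiv0$. By \eqref{eq:simons}, $B(\cdot,\vec v)=0$, so $B\equiv0$. This contradicts $\lambda=2$.
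\end{proof}

\subsection{The blow-down at positive times}

Assume now that $\ell_1$ and $\ell_2$ are not parallel and that $\Sigma$ is oriented. We orient each slice by the unit tangent $T$ for which $(\nabla z,T)$ is positive. Let $T_1,T_2$ be the resulting directions of $\ell_1,\ell_2$. Let $\Gamma$ be the shorter closed arc between them in the unit circle of $\Pi$.

\begin{prop}\label{prop:wake}
For $t>0$, every blow-down equals $\sqrt{2t}\,(\gamma\cup-\gamma)$, where $\gamma$ is the self-expander asymptotic to the rays $-\R_+T_1$ and $\R_+T_2$. The convergence is smooth away from $\{x=0,t=0\}$. The oriented unit tangent of each of the two curves runs once through the interior of $\Gamma$.
\end{prop}

\begin{proof}
We first show that $\nu_t$ cannot remain the union of the two lines until a positive time $2t'$. If it did, Proposition \ref{prop:sheets} and (B2) would show that $\Sigma$ meets the boundary of
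\[
\{|x|\leq2Lr_j,\ -t'r_j^2\leq z\leq r_j^2\}
\]
in two closed curves, one following each plane. The first crosses the core curve of the half-strip $S_1$ once, and misses that of $S_2$. But the two core curves are proper rays in a single annular end, by Lemmas \ref{lem:finite} and \ref{lem:end}. A closed curve far out in that end has the same intersection number mod $2$ with both. This is a contradiction.

A point of Gaussian density $2=\lambda$ at a positive time would make $\nu_t$ self-similar about that point. Then $\nu_t$ would be the union of the two lines until that time. So all densities at positive times are less than $2$. By (B1), the tangent flows of $\nu_t\subset\Pi$ have no junctions. They are therefore lines or circles of multiplicity one \cite{AL}. By (B2), $\nu_t$ is a smooth embedded curve shortening flow for $t>0$, except for round extinctions of closed components.

We next rescale by $\sqrt t$ about points with $|x|/\sqrt t\to\infty$. Any nonempty limit is a line of multiplicity one, by (B2). So, outside a disc $\{|x|\leq C\sqrt t\}$, the curve $\nu_t$ consists of four arcs. They are asymptotic to the four rays, uniformly on bounded time intervals. A closed component could be followed back to $t=0$, enclosing an increasing area inside these shrinking discs. Hence there is none.

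So $\nu_t$ consists of two disjoint curves, each joining adjacent rays. The orientation determines which rays are joined. By the avoidance principle, each curve lies between the translates, by $\pm\varepsilon$ along the bisector, of the expanding solution \cite{EH} which starts from its two rays. Letting $\varepsilon\to0$ identifies it with that solution. The last assertion holds because the expander is strictly convex.
\end{proof}

\section{The Gauss map of a translator in \texorpdfstring{$\R^4$}{R4}}\label{sec:gauss}

We identify $\R^4$ with the quaternions so that $\vec v=1$. Thus $X=z+x$ with $x\in\operatorname{Im}\mathbb H=\R^3$. For a positive orthonormal tangent frame $e_1,e_2$ of an oriented surface, set
\[
G\doteq e_2\bar e_1,\qquad G'\doteq\bar e_2e_1 .
\]
These maps do not depend on the frame, and they take values in $\mathbb S^2\subset\operatorname{Im}\mathbb H$. The pair $(G,G')$ identifies the Grassmannian of oriented planes with $\mathbb S^2\times\mathbb S^2$. The reflection $X\mapsto\bar X$ preserves translators and exchanges $G$ with $G'$. For $e\in\mathbb S^2$, the function $\langle G,e\rangle$ is the cosine of the K\"ahler angle for the complex structure given by left multiplication by $e$.

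\subsection{A degree inequality}

In this subsection $\Sigma\subset\R^4$ is any oriented solution of \eqref{eq:translator}. The Hodge star is normalized by $(*\omega)(e_2)=\omega(e_1)$.

\begin{lem}\label{lem:identity}
One has
\begin{equation}\label{eq:gauss}
*(dG+G\,dz)=G\times dG+dx,\qquad\Delta_\rho G=-|\nabla G|^2G .
\end{equation}
\end{lem}

\begin{proof}
Write $h_{ij}=B(e_i,e_j)$. Then $\nabla_iG=h_{i2}\bar e_1+e_2\bar h_{i1}$. Orthogonal quaternions satisfy $a\bar b=-b\bar a$ and $\bar ab=-\bar ba$. Hence
\[
G\times\nabla_2G=G\,\nabla_2G=h_{12}\bar e_1-e_2\bar h_{22}.
\]
Since $\bH=1-(\nabla_1z)e_1-(\nabla_2z)e_2$, we obtain
\[
\nabla_1G-G\times\nabla_2G=e_2\overline{\bH}=e_2-(\nabla_1z)G-\nabla_2z=\nabla_2x-(\nabla_1z)G .
\]
This holds in every positive frame, which proves the first identity. Its exterior derivative is $\Delta_\rho G+|\bH|^2G=2\nabla_1G\times\nabla_2G$. So $\Delta_\rho G$ is parallel to $G$. This gives the second identity, which is also found in \cite{Qi}.
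\end{proof}

\begin{thm}\label{thm:degree}
Let $D\subset\Sigma$ be a compact domain, and let $e\in\mathbb S^2$ satisfy $\langle G,e\rangle<0$ on $\partial D$. Then the degree $d$ of $G|_D$ at the value $e$ satisfies $d\leq0$. Equality holds if and only if $\langle G,e\rangle\leq0$ on $D$.
\end{thm}

\begin{proof}
Let $w\doteq\langle G,e\rangle$. If $w\leq0$ on $D$, then clearly $d=0$. Suppose that $w>0$ somewhere. For a small regular value $\varepsilon>0$, let $D_\varepsilon\doteq D\cap\{w\geq\varepsilon\}$. It is mapped by $G$ to a spherical cap about $e$, boundary to boundary, with degree $d$.

If $\theta$ is the longitude about $e$, then $\langle G\times dG,e\rangle=(1-w^2)\,d\theta$. We integrate the $e$-component of the first identity in \eqref{eq:gauss} over $\partial D_\varepsilon$. Since $dx$ is exact and $\Delta z=|\bH|^2$,
\[
2\pi(1-\varepsilon^2)\,d=-\int_{\partial D_\varepsilon}|\nabla w|+\varepsilon\int_{D_\varepsilon}|\bH|^2 .
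\]
The second identity gives
\[
\int_{\partial D_\varepsilon}e^z|\nabla w|=\int_{D_\varepsilon}e^zw\,|\nabla G|^2 .
\]
The right-hand side increases to a positive limit as $\varepsilon\to0$. Since $e^z$ is bounded on $D$, we conclude that $d<0$.
\end{proof}

\subsection{The Lagrangian structure}

\begin{prop}\label{prop:lag}
Let $\Sigma\subset\R^4$ be as in Proposition \ref{prop:wake}. Assume that $\Sigma$ is simply connected, or that $G(\Sigma)$ is not dense in $\mathbb S^2$. Then, possibly after the reflection $X\mapsto\bar X$, one has $G(\Sigma)\subset\Gamma$.
\end{prop}

\begin{proof}
Fix $R$ large, let $r_j\to\infty$, and set
\[
D_j\doteq\Sigma\cap\{|x|\leq Rr_j,\ |z|\leq r_j^2\}.
\]
By Proposition \ref{prop:wake}, $\partial D_j$ is a single closed curve. It consists of two top arcs, two bottom arcs, and four sides along which $z$ is strictly monotone. On $\partial D_j$, the tangent planes approach planes with positive frames $(1,T)$, $T\in\Gamma$. For such planes $G=T$ and $G'=-T$.

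Call $e\in\mathbb S^2$ \emph{admissible} if $\langle e,T_1\rangle<0$ and $\langle e,T_2\rangle<0$. Fix such an $e$. For large $j$, the degree $d_j$ of $G|_{D_j}$ at $e$ and the degree $d_j'$ of $G'|_{D_j}$ at $-e$ are defined. Since $\mathbb S^2\setminus\Gamma$ is connected, the degree of $G|_{D_j}$ at any fixed point outside $\Gamma$ equals $d_j$ for large $j$. In particular, $d_j=0$ if $G(\Sigma)$ is not dense.

Suppose instead that $\Sigma$ is simply connected. Then $D_j$ is a disc. By the Poincar\'e--Hopf formula, the zeros of $\vec v^\top=\nabla z$ in $D_j$ have total index $\chi(D_j)-2=-1$, where $2$ is the number of bottom arcs.

The Euler class of the tautological bundle over $\mathbb S^2\times\mathbb S^2$ is the sum of the two generators. Indeed, it is symmetric in the two factors, and the unit sphere of $\operatorname{Im}\mathbb H$ has $\chi=2$ and $G=G'=\mathrm{id}$. Now $(G,G')$ maps $\partial D_j$ into the contractible set
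\[
\{\langle G,e\rangle<0<\langle G',e\rangle\}.
\]
The section $\vec v^\top$ has no zeros on this set, since $\vec v^\top=0$ implies $G=G'$. The total index is therefore the relative Euler number, and
\[
d_j+d_j'=-1 .
\]
Both integers are nonpositive, by Theorem \ref{thm:degree} applied to $X$ and to $\bar X$. So one of them is zero. After passing to a subsequence, and reflecting if necessary, $d_j=0$.

In either case, Theorem \ref{thm:degree} gives $\langle G,e\rangle\leq0$ on all of $\Sigma$, for every admissible $e$. By duality, $G$ takes values in the convex cone generated by $T_1$ and $T_2$.
\end{proof}

\section{Rigidity in codimension two}\label{sec:rigid}

At this point $\Sigma$ is Lagrangian, which is the setting of \cite{TP}. To keep the paper self-contained, we identify it by a short index argument in the style of Hopf, compare \cite{GM}.

\begin{prop}\label{prop:JLT}
Let $\Sigma\subset\R^4$ be as in Proposition \ref{prop:wake}, with $G(\Sigma)\subset\Gamma$. Then $\Sigma$ is congruent to a translator \eqref{eq:JLT}.
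\end{prop}

\begin{proof}
Put $T(y)\doteq\qi\cos y-\qj\sin y$ and $N(y)\doteq\qi\sin y+\qj\cos y$. After a horizontal rotation, $\Gamma=T([-a,a])$ with $0<a<\pi/2$. Let $y\doteq\langle x,\qk\rangle$. The $\qk$-component of \eqref{eq:gauss} shows that $G=T(y)$ after a translation. The strong maximum principle gives $|y|<a$. Define $\xi$ and $\eta$ by $x=\xi T(y)+\eta N(y)+y\qk$. Then
\[
dX=dz+(d\xi+\eta\,dy)T+(d\eta-\xi\,dy)N+dy\,\qk .
\]
Let $J$ be the rotation by $\pi/2$ in $T\Sigma$. The identity $dX\circ J=G\,dX$ gives
\begin{equation}\label{eq:CR}
dy\circ J=d\eta-\xi\,dy,\qquad dz\circ J=-(d\xi+\eta\,dy).
\end{equation}
As in Appendix \ref{app}, the two expanders of Proposition \ref{prop:wake} are $\pm(h'T+hN)$. The function $A\doteq h'/h$ is a decreasing bijection of $(-a,a)$ onto $\R$. We set $A(\pm a)\doteq\infty\in\R\cup\{\infty\}$.

\emph{Step 1: $(\eta,y)$ is a diffeomorphism onto $\R\times(-a,a)$.} Fix $y_*\in(-a,a)$, and take $D_j$ as in Proposition \ref{prop:lag} with $R$ large. The level set $\{y=y_*\}$ meets $\partial D_j$ at exactly two points, transversally. At these points $\eta=\pm(\sqrt2\,h(y_*)+o(1))r_j$.

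Inside $D_j$ the level set is a finite graph. By \eqref{eq:CR}, $\eta$ is strictly monotone along each edge, and we orient the edges accordingly. At a critical point of $y$, incoming and outgoing edges alternate. There are no oriented cycles. Hence the graph is a single arc without critical points. Letting $j\to\infty$ proves the claim.

In these coordinates $J\partial_\eta=\partial_y+\xi\partial_\eta$, and \eqref{eq:CR} becomes
\begin{equation}\label{eq:system}
\xi_y+\xi\xi_\eta+\eta=z_\eta,\qquad z_y+\xi z_\eta=-\xi_\eta .
\end{equation}

\emph{Step 2: behaviour at infinity.} We claim that, along any sequence of points:
\begin{enumerate}
\item[(a)] if $|\eta|\to\infty$ and $y\to y_*\in[-a,a]$, then $\xi/\eta\to A(y_*)$ in $\R\cup\{\infty\}$;
\item[(b)] if $|y|\to a$ while $\xi$ and $\eta$ stay bounded, then $z\to+\infty$.
\end{enumerate}
In both cases the points diverge. Blow down by $r_j=\max\{|x_j|,\sqrt{|z_j|}\}$, and let $(\bar x,\bar t)\neq(0,0)$ be the limit point.

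If $\bar t>0$, then $\bar x$ lies on an expander with tangent $T(y_*)$, and (a) follows. If $\bar t\leq0$ and $\bar x\neq0$, then $y_*=\pm a$ and $\bar x$ is parallel to $T(y_*)$, so again (a) follows. If $\bar x=0$, then $\bar t<0$ and the points lie on the sheets. There $\eta$ is bounded, by Proposition \ref{prop:planes}, so this case does not arise in (a). In (b) we have $\bar x=0$, and hence $\bar t<0$.

\emph{Step 3: $\xi_\eta=A(y)$.} Let $\delta,\zeta\in\R$ and $q\in\operatorname{span}\{\qi,\qj\}$. Write $q_T=\langle q,T(y)\rangle$ and $q_N=\langle q,N(y)\rangle$. The functions
\begin{equation}\label{eq:models}
\tilde\xi=A(y-\delta)(\eta-q_N)+q_T,\qquad\tilde z=\zeta-\frac{(\eta-q_N)^2}{2h(y-\delta)^2}-\log h(y-\delta)
\end{equation}
describe congruent copies of \eqref{eq:JLT}. They solve \eqref{eq:system} for $|y-\delta|<a$. They satisfy (a) and (b), with $y-\delta$ in place of $y$.

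Suppose that $\xi_\eta\neq A(y_0)$ at some point $(\eta_0,y_0)$. There is $\delta\neq0$ such that $\xi_\eta=A(y_0-\delta)$ at that point. We choose $q_N(y_0)$, $q_T(y_0)$ and $\zeta$, in this order, to match $z_\eta$, $\xi$ and $z$ there as well. On the strip $\R\times I$, where $I\doteq(-a,a)\cap(\delta-a,\delta+a)$, let
\[
\Psi\doteq(\xi-\tilde\xi)-i(z-\tilde z).
\]
By \eqref{eq:system}, $(J\partial_\eta-i\partial_\eta)\Psi=O(|\Psi|)$ locally. The function $\Psi$ is analytic and, by (a), not identically zero. At each zero, its lowest Taylor term is therefore a holomorphic monomial. So the zeros are isolated, and their local degrees all have the same sign. At $(\eta_0,y_0)$ the local degree has absolute value at least two.

We now compute the total degree. At every $y\in\bar I$, the values $A(y)$ and $A(y-\delta)$ differ in $\R\cup\{\infty\}$. By (a), there is $R$ such that $\operatorname{Re}\Psi\neq0$ for $|\eta|\geq R$, with opposite signs on the two half-strips. Consider $|\eta|\leq R$ and $y$ close to an endpoint of $I$. There, one of the two solutions is bounded and the other satisfies (b). So $\operatorname{Re}\Psi=0$ forces $\operatorname{Im}\Psi>0$ near one endpoint, and $\operatorname{Im}\Psi<0$ near the other. Hence $\Psi$ has winding number $\pm1$ along the boundary of any large rectangle in the strip. This is a contradiction.

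\emph{Step 4: conclusion.} By Step 3 and \eqref{eq:system},
\[
\xi=A\eta+\xi_0(y),\qquad z=-\frac{\eta^2}{2h^2}+z_1(y)\eta+z_0(y),
\]
where
\[
\xi_0'=z_1-A\xi_0,\qquad z_1'=h^{-2}\xi_0-Az_1,\qquad z_0'=-A-\xi_0z_1 .
\]
The solutions \eqref{eq:models} with $\delta=0$ realize all initial data for this system. Hence $\Sigma$ is one of them.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
The smallest affine subspace parallel to $\vec v$ which contains $\Sigma$ has dimension $\dim V$. This is at most $2\lambda$ by Corollary \ref{cor:dim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Since $\lambda<3$, inequality \eqref{eq:entropy} leaves four possibilities for a blow-down: a line, a circle, a line and a circle, or two lines.

In the first case $\lambda=1$, and $\Sigma$ is a plane by Theorem \ref{thm:codim}. In the second case $\lambda=\sqrt{2\pi/e}<2$. Then $\Sigma$ is embedded, and it lies in a $3$-dimensional subspace by Theorem \ref{thm:codim}. It is the bowl soliton by \cite{He}.

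In the third case $\lambda>2$. Moreover, the half-cylinder is an end which does not contain the planar sheet, so $\Sigma$ is not simply connected. Both sets of hypotheses exclude this case.

In the last case $\lambda=2$. By Lemma \ref{lem:end}, $\Sigma$ has one end, so it is simply connected under either hypothesis. It is also embedded. Indeed, at a double point the Gaussian density would equal the entropy, and the monotonicity formula would force $\Sigma$ to be flat.

If $\ell_1$ and $\ell_2$ are parallel, then $\Sigma$ lies in a slab of a $3$-dimensional subspace, by Proposition \ref{prop:planes}. Chini's theorem \cite[Theorem 1]{Ch} shows that it is mean convex. By \cite{SX,HIMW}, it is a grim reaper cylinder or a $\Delta$-wing.

If the lines are not parallel, Theorem \ref{thm:codim} allows us to regard $\Sigma$ as a surface in $\R^4$. Propositions \ref{prop:lag} and \ref{prop:JLT} then give alternative (2).
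\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sympl}]
Suppose that $\Sigma$ lies in no hyperplane. Then $\lambda=2$ by Theorem \ref{thm:codim}, and the lines $\ell_1,\ell_2$ are not parallel by Proposition \ref{prop:planes}. Identify $\mathbb C^2$ with $\mathbb H$ so that $\vec v=1$ and the complex structure is left multiplication by $\qk$. The symplectic form orients $\Sigma$, and $\langle G,\qk\rangle>0$. So $G(\Sigma)$ is not dense, and Propositions \ref{prop:lag} and \ref{prop:JLT} apply.
\end{proof}

\appendix

\section{The Joyce--Lee--Tsui translators}\label{app}

Let $T$ and $N$ be as in Section \ref{sec:rigid}, so that $T'=-N$ and $N'=T$. Parametrize a self-expander $\gamma$, other than a line, so that its tangent line at $\gamma(y)$ is parallel to $T(y)$, with $|y|<a$. Let $h\doteq\langle\gamma,N\rangle$. Then $\gamma=h'T+hN$ and $\gamma'=(h''+h)T$. After replacing $\gamma$ by $-\gamma$ if necessary, the equation $\vec\kappa=\gamma^\perp$ reads
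\[
h''+h=-\frac1h,\qquad h>0\ \text{ on }(-a,a),\qquad h(\pm a)=0 .
\]
It has the first integral $h'^2+h^2+2\log h=|\gamma|^2+2\log h$. So $|h'|\to\infty$ at the endpoints. The function $A=h'/h$ satisfies $A'+A^2+1=-h^{-2}$, and it decreases from $+\infty$ to $-\infty$. Each value $h(0)>0$, with $h'(0)=0$, gives such a solution.

Up to a vertical translation, \eqref{eq:JLT} is
\[
X(s,y)=\bigl(s\gamma(y),\ y,\ -\tfrac12s^2-\log h(y)\bigr).
\]
With $\eta=sh$, this is \eqref{eq:models} for $\delta=\zeta=0$ and $q=0$. Let $d\sigma=dy/h$ and $E\doteq s^2+|\gamma|^2$. Then $X_s=(\gamma,0,-s)$ and $X_\sigma=(-sT,h,-h')$. So the induced metric is $E(ds^2+d\sigma^2)$, and
\[
E\,\bH=X_{ss}+X_{\sigma\sigma}=h\,(sN,h',h)=E\,\vec v^\perp .
\]
Hence $|\bH|^2=h^2/E$. Moreover, $(\partial_s^2+\partial_\sigma^2)\log E=2h^2/E+4h^2/E^2$. The Gauss equation gives
\[
\frac{|B|^2}{|\bH|^2}=1+\frac2E+\frac4{E^2}.
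\]
The minimum of $E$ is $h(0)^2$. The best pinching constant is therefore $1+2h(0)^{-2}+4h(0)^{-4}$, which takes every value in $(1,\infty)$.

\end{document}
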